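\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Mthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}

\title[Dense rational equivalence orbits]{Analytically dense rational equivalence orbits on Calabi--Yau hypersurfaces via osculating lines}
\author{Claude}
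\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\mathbb{P}^{n+1}_{\mathbb{C}}$ be a general hypersurface of degree $n+2$, where $n\ge3$. We prove that, for every point $x\in X$, the points rationally equivalent to $x$ are dense in $X$ for the classical topology. This extends Maclean's density theorem from $K3$ surfaces to the quintic threefold and to Calabi--Yau hypersurfaces of every dimension. We also show that every non-constant holomorphic disc in $X$ meets a constant cycle divisor. The proof linearizes the relation among collinear points along a constant cycle divisor. In the resulting chart, local limits of constant cycle divisors form a real vector space, and the implicit function theorem turns transverse incidences with these limits into exact rational equivalences. No covering by elliptic curves or abelian varieties is used. Finally, we prove that constant cycle divisors are dense on every smooth hypersurface of degree $n+2$.
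\end{abstract}

\maketitle

\section{Introduction}

The \emph{orbit} of a point $x$ on a smooth projective variety $X$ is the set
\[
O_x=\{y\in X:[y]=[x]\text{ in }\CH_0(X)\}.
\]
Its size reflects the canonical bundle. A Fano manifold consists of a single orbit, while on a very general hypersurface of large degree every orbit is a single point \cite{CLS}. Between these extremes, Maclean proved that the orbit of a general point on a general projective $K3$ surface is dense in the classical topology \cite{Maclean}. We ask whether density persists on Calabi--Yau manifolds of higher dimension. The question belongs to Voisin's programme on zero-cycles and $K$-correspondences \cite{Voisin_K}, \cite[Problem~2]{Voisin_Problems}, and its basic test case is the quintic threefold. We answer it affirmatively for general Calabi--Yau hypersurfaces of every dimension, and for all of their points.

\medskip

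All varieties are complex. We fix $n\ge3$ and a smooth hypersurface $X\subset\Pb^{n+1}$ of degree $n+2$. Topological terms refer to the classical topology unless the Zariski topology is named. A property holds for \emph{general} $X$ if it holds on a non-empty Zariski open subset of the space of equations. An irreducible divisor on $X$ is a \emph{constant cycle divisor} if all its points are rationally equivalent on $X$.

\medskip

The $K3$ case shows where the difficulty lies. A projective $K3$ surface is covered by curves of geometric genus one. Translation by a torsion point on such a curve preserves rational equivalence on the surface, and torsion points are dense on the curve. Two families of these curves then give density on the surface. A very general Calabi--Yau hypersurface of higher dimension is not swept out by abelian varieties of dimension at least two, and Clemens' conjecture predicts that a very general quintic threefold is not swept out by elliptic curves either \cite{Voisin_Nori}. Our main theorem gives density without such a covering.

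\begin{Mthm}\label{thm:main}
Let $n\ge3$, and let $X\subset\Pb^{n+1}$ be a general hypersurface of degree $n+2$.
\begin{enumerate}[\normalfont(1)]
\item For every $x\in X$, the orbit $O_x$ is dense in $X$.
\item The image of every non-constant holomorphic map from a disc to $X$ meets a constant cycle divisor.
\end{enumerate}
\end{Mthm}

Thus the points of any zero-cycle can be moved, one at a time, into arbitrarily small prescribed open sets without changing its class. All constant cycle divisors lie in a single orbit. For that orbit we need no generality assumption.

\begin{thm}\label{thm:all-smooth}
Let $n\ge3$. On every smooth hypersurface of degree $n+2$ in $\Pb^{n+1}$, the union of the constant cycle divisors is dense.
\end{thm}

The only rational equivalences we use come from lines. A line meets $X$ in $n+2$ points whose sum has a fixed class. If $n$ of these points lie on constant cycle divisors, the class of either remaining point determines that of the other. The lines through $x$ depend on $n$ parameters, so we must solve $n$ incidence equations in $n$ unknowns near a prescribed line. There are only countably many constant cycle divisors. We therefore solve the equations first for local limits of these divisors. If the solution is transverse, the implicit function theorem gives nearby solutions for the divisors themselves.

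To produce enough limits, we use lines with contact of order at least $n+1$. Such a line, transverse to a constant cycle divisor $D$, determines a local contraction onto $D$ with normal multiplier $-1/n$. In coordinates linearizing this contraction, the collinearity relation becomes addition of graphs over $D$ after rescaling. The limit graphs form a closed $\Zb[1/n]$-module, hence a real vector space. A determinant calculation at a point where $n$ branches of constant cycle divisors cross shows that this space has enough first jets. We then propagate the conclusion along divisors, and finally to all of $X$.

\medskip

If $X$ is defined over $\overline{\Qb}$, the Bloch--Beilinson conjectures predict that all its algebraic points are rationally equivalent. The Zariski open set in Theorem~\ref{thm:main} contains such hypersurfaces, and we obtain one consequence of this prediction unconditionally.

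\begin{cor}\label{cor:arithmetic}
Suppose that $X$ is as in Theorem~\ref{thm:main} and is defined over $\overline{\Qb}$. Then a single orbit contains a dense set of algebraic points of every irreducible curve $C\subset X$ defined over $\overline{\Qb}$.
\end{cor}

Voisin introduced the correspondences cut out by rational curves having two moving contact points with an anticanonical divisor and all other intersection points on a fixed divisor of it \cite[\S2]{Voisin_K}. The local maps below are branches of correspondences of this kind. Huybrechts developed the theory of constant cycle curves on $K3$ surfaces \cite{Huybrechts}, and Bazhov constructed constant cycle divisors on Calabi--Yau hypersurfaces from lines of maximal contact \cite{Bazhov}. Riedl and Yang showed that the orbit of a general point of a very general Calabi--Yau hypersurface contains a second point \cite[Prop.~4.4]{RY}. To our knowledge, density of the orbit of a general point was not known for a general Calabi--Yau hypersurface of any dimension $n\ge3$.

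Two analytic ideas come from holomorphic dynamics. Rescaling by a linearized contraction to obtain continuous families in the closure of a pseudogroup is the method of Nakai \cite{Nakai} and Loray--Rebelo \cite{LR}. The proof of Theorem~\ref{thm:all-smooth} is a first main theorem estimate of the type used by Russakovskii--Shiffman \cite{RS}.

\begin{rmk}
Generality enters only through the configuration of lines in Proposition~\ref{prop:general}, and Theorem~\ref{thm:main} holds for every smooth $X$ carrying that configuration. We do not prove density of all orbits on the remaining smooth hypersurfaces.
\end{rmk}

\subsection{Outline of the paper}

Section~\ref{sec:cycles} collects the facts about zero-cycles that we need and sets up the incidence equations. Section~\ref{sec:density} contains the density arguments. Subsections~\ref{subsec:balanced} and~\ref{subsec:chart} construct the linearizing chart and its vector space of graphs. Subsection~\ref{subsec:propagation} passes from one open set to all of $X$, and Subsection~\ref{subsec:crossing} produces that open set on a general hypersurface. Subsection~\ref{subsec:proofs} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:arithmetic}, and Subsection~\ref{subsec:all-smooth} proves Theorem~\ref{thm:all-smooth}.

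\section{Zero-cycles and incidence conditions}\label{sec:cycles}

Our reference for zero-cycles is \cite[Ch.~10]{Voisin_Book}. We write $F$ for an equation of $X$, $h$ for the hyperplane class, and $\Omega$ for a nowhere vanishing holomorphic $n$-form. By the Lefschetz theorems, $H^1(X,\Cb)=0$ and $\Pic X=\Zb h$.

\subsection{The neutral locus}

For $x\in X$, put
\[
c(x)=[x]-\frac{h^n}{n+2}\in\CH_0(X)\otimes\Qb,
\qquad
N=\{x\in X:c(x)=0\}.
\]
We call a subset or germ \emph{neutral} if it is contained in $N$. Since the Albanese variety of $X$ is trivial, $\CH_0(X)$ is torsion-free by Roitman's theorem \cite{Roitman}. Hence the orbits are the fibres of $c$. If a line $\ell\not\subset X$ cuts out the divisor $z_1+\cdots+z_{n+2}$, then
\begin{equation}\label{eq:line}
c(z_1)+\cdots+c(z_{n+2})=0.
\end{equation}

We use two results going back to Mumford \cite{Mumford}, \cite[Ch.~10]{Voisin_Book}. Let $f_1,f_2\colon S\to X$ be morphisms from a smooth irreducible variety, and let $\lambda\in\Qb$.
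\begin{enumerate}[(M1)]
\item The locus where $c\circ f_2=\lambda\,c\circ f_1$ is a countable union of closed algebraic subsets of $S$.
\item If this locus is all of $S$, then $f_2^*\Omega=\lambda f_1^*\Omega$.
\end{enumerate}

\begin{lem}\label{lem:neutral}
An irreducible divisor on $X$ is a constant cycle divisor if and only if it is neutral. There are at most countably many such divisors, and every neutral germ of a smooth analytic hypersurface lies in one of them.
\end{lem}

\begin{proof}
A neutral divisor lies in one orbit. Conversely, a constant cycle divisor of class $kh$ supports a zero-cycle of class $kh^n$, so it is neutral. By (M1) and (M2), the set $N$ is a countable union of proper closed subvarieties. This gives countability. By Baire's theorem and the identity theorem, one of these subvarieties contains any given neutral germ of a smooth hypersurface.
\end{proof}

\subsection{Limit germs and transverse lines}

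\begin{defn}\label{def:limit}
A germ $L$ of a smooth hypersurface at $z\in X$ is a \emph{limit germ} if there are holomorphic functions $f_k\to f$, converging uniformly on a neighbourhood of $z$, such that
\[
L=\{f=0\},\qquad df(z)\ne0,\qquad \{f_k=0\}\subset N\quad\text{for all }k.
\]
The point $z$ is \emph{flexible} if the conormals of the limit germs at $z$ are Zariski dense in the projective space $\Pb(T_z^*X)$. We write $U\subset X$ for the interior of the set of flexible points.
\end{defn}

Our goal is to prove $U=X$. A line $\ell$ is \emph{transverse} if it meets $X$ in $n+2$ distinct points, which we label $x,y,z_1,\ldots,z_n$. Choose affine coordinates $(t,v)\in\Cb\times\Cb^n$ in which $\ell=\{v=0\}$ and all these points are finite. At each of them, $dv$ identifies the tangent space of $X$ with $\Cb^n$. The conormals of smooth hypersurface germs $L_i$ at the points $z_i$ thus give linear forms $a_i$ on $\Cb^n$. We say that $L_1,\ldots,L_n$ are \emph{independent along $\ell$} if the $a_i$ are linearly independent.

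Write the nearby lines as $v=\alpha+\beta t$. The linearized conditions for meeting the germs $L_i$ are
\begin{equation}\label{eq:incidence}
a_i\bigl(\alpha+t(z_i)\beta\bigr)=0\qquad(1\le i\le n).
\end{equation}

\begin{lem}\label{lem:transfer}
Let $\ell$ be a transverse line on which $z_1,\ldots,z_n$ are flexible.
\begin{enumerate}[\normalfont(1)]
\item The point $y$ is a limit of points $y_k$ with $c(y_k)=-c(x)$.
\item The point $x$ is flexible if and only if $y$ is flexible.
\end{enumerate}
\end{lem}

\begin{proof}
By flexibility, we can choose successively limit germs $L_i=\{f_i=0\}$ at $z_i$ that are independent along $\ell$. Let $f_{i,k}\to f_i$ be as in Definition~\ref{def:limit}. The lines near $\ell$ are parametrized by the pairs $(x',y')\in X\times X$ near $(x,y)$, and their other intersection points $z_i(x',y')$ are holomorphic. Consider the equations
\[
f_i\bigl(z_i(x',y')\bigr)=0\qquad(1\le i\le n).
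\]
A tangent vector with $dx'=0$ satisfies $\alpha=-t(x)\beta$. Then \eqref{eq:incidence} reads $(t(z_i)-t(x))a_i(\beta)=0$ for all $i$, and forces $\alpha=\beta=0$. Hence the Jacobian with respect to $y'$ is invertible. The same holds for $x'$, so the equations define a germ of a biholomorphism $\gamma\colon(X,x)\to(X,y)$.

Uniform convergence of holomorphic functions implies local uniform convergence of their derivatives. For large $k$, the implicit function theorem therefore applies to the equations $f_{i,k}(z_i(x',y'))=0$ on a fixed neighbourhood. It gives holomorphic solutions $y'=\gamma_k(x')$ converging uniformly to $\gamma$ near $x$. By \eqref{eq:line}, we have $c\circ\gamma_k=-c$. Taking $y_k=\gamma_k(x)$ proves (1).

If $f_k\to f$ defines a limit germ at $y$, then $f_k\circ\gamma_k\to f\circ\gamma$ defines one at $x$. Thus flexibility of $y$ implies that of $x$, and (2) follows by symmetry.
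\end{proof}

\section{Local linearization and density of orbits}\label{sec:density}

We construct limit germs by letting $n+1$ of the points in \eqref{eq:line} come together. Throughout this section, put
\[
(m_1,m_2,m_3)=(1,1,n-1),\qquad\mu=-\frac1n.
\]

\subsection{Balanced osculating lines}\label{subsec:balanced}

Let $\cT$ be the scheme of tuples $(\ell,x_1,x_2,x_3)$, where $\ell\not\subset X$ is a line and
\[
\ell\cdot X=m_1x_1+m_2x_2+m_3x_3+r
\]
as divisors on $\ell$. The residual point defines a morphism $r\colon\cT\to X$. The subscheme $\Sigma=\{x_1=x_2=x_3\}$ parametrizes pairs $(p,\ell)$ with contact of order at least $n+1$ at $p$. Let $e\colon\Sigma\to X$ send such a pair to $p$.

Given $(p,\ell)\in\Sigma$, choose affine coordinates $(t,v)$ centred at $p$, with $\ell=\{v=0\}$ and with the residual point finite. After scaling,
\begin{equation}\label{eq:normal-form}
F=t^{n+1}(t-t_0)+v\cdot g(t)+O(|v|^2),
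\end{equation}
where $g=(g_1,\ldots,g_n)$ is a vector of polynomials. We allow $t_0=0$.

\begin{defn}
The line $\ell$ is \emph{balanced at $p$} if $g_1,\ldots,g_n$ form a basis of $\Cb[t]/(t^n)$.
\end{defn}

Let $\widehat\ell\subset\Cb^{n+2}$ be the plane defining $\ell$. The definition says that differentiating the homogeneous equation $F$ induces an isomorphism from $\Cb^{n+2}/\widehat\ell$ to the sections of $\cO(n+1)$ on the subscheme $np\subset\ell$. It is therefore independent of coordinates and Zariski open on $\Sigma$.

\begin{lem}\label{lem:tangent}
Let $\ell$ be balanced at $p$, with direction $\xi=\partial/\partial t\in T_pX$. At $(p,\ell)$, the schemes $\cT$ and $\Sigma$ are smooth, and $e,r\colon\Sigma\to X$ are \'etale. The tangent space of $\cT$ is
\[
T\Sigma\oplus K,\qquad K=\Bigl\{\tau\in\Cb^3:\sum_i m_i\tau_i=0\Bigr\},
\]
and on $K$ we have $dx_i=\tau_i\xi$ and $dr=0$.
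\end{lem}

\begin{proof}
Use the coordinates $\alpha,\beta$ of the line and $\tau_i=t(x_i)$. The scheme $\cT$ is cut out by the $n+1$ equations expressing that $\prod_i(t-\tau_i)^{m_i}$ divides $F(t,\alpha+\beta t)$. Their linearization is
\[
(\alpha+\beta t)\cdot g(t)\equiv t_0\Bigl(\sum_i m_i\tau_i\Bigr)t^n\pmod{t^{n+1}}.
\]
Since $\ell$ is balanced, $g(0)\ne0$, and $\beta\mapsto t\beta\cdot g(t)$ is an isomorphism onto $t\Cb[t]/(t^{n+1})$. The equations thus have independent differentials, also after imposing $\tau_1=\tau_2=\tau_3$. They require $\alpha\cdot g(0)=0$ and determine $\beta$ from $\alpha$ and $\sum_i m_i\tau_i$. As $T_pX=\{(\tau,\alpha):\alpha\cdot g(0)=0\}$, the map $e$ is \'etale.

The tangent vectors with $\alpha=\beta=0$ and $\sum_i m_i\tau_i=0$ form a complement $K$ to $T\Sigma$. Along them, both $F(t,\alpha+\beta t)$ and $\prod_i(t-\tau_i)^{m_i}$ are constant to first order, so $dr=0$.

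Finally, take a tangent vector $(\alpha,\beta,\tau)$ to $\Sigma$ with $dr=0$. Then $\alpha=-t_0\beta$, and differentiating the factorization of $F(t,\alpha+\beta t)$ gives
\[
(t-t_0)\,\beta\cdot g(t)=(t-t_0)\bigl(b\,t^{n+1}-(n+1)\tau t^n\bigr)
\]
for some $b\in\Cb$. Hence $\beta\cdot g\equiv0\pmod{t^n}$. It follows that $\beta=0$, and then $\alpha=0$ and $\tau=0$. Thus $r$ is \'etale on $\Sigma$.
\end{proof}

In particular, a balanced line at $p$ extends uniquely to a holomorphic field of balanced lines at the nearby points. We use the same symbol for the line and for this field. A balanced line is \emph{transverse to} a smooth hypersurface germ $H\subset X$ at $p$ if $\xi\notin T_pH$.

\subsection{The linearizing chart}\label{subsec:chart}

Fix a neutral smooth hypersurface germ $H$ at $p$, and a balanced line $\ell$ at $p$ transverse to $H$. We work near $(p,\ell)\in\cT$. The germ $H'=r(e^{-1}H)$ is a smooth hypersurface by Lemma~\ref{lem:tangent}, and it is neutral by \eqref{eq:line}. Put
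\[
\cT_H=r^{-1}(H')\subset\cT.
\]
This is a smooth germ of dimension $n+1$. It contains the \emph{diagonal} $e^{-1}H\simeq H$, its tangent space is $T_pH\oplus K$, and
\begin{equation}\label{eq:three-term}
m_1c(x_1)+m_2c(x_2)+m_3c(x_3)=0\qquad\text{on }\cT_H.
\end{equation}

\begin{lem}\label{lem:chart}
A neighbourhood of $p$ has coordinates $(u,w)\in B\times\Db$, where $B$ is a ball and $\Db$ is a disc centred at zero, with the following properties.
\begin{enumerate}[\normalfont(1)]
\item We have $H=\{w=0\}$, and along $H$ the vector $\partial/\partial w$ is tangent to the field $\ell$.
\item The map $\rho(u,w)=(u,\mu w)$ satisfies $c\circ\rho=\mu c$.
\end{enumerate}
\end{lem}

\begin{proof}
The locus $\{x_2=x_3\}\subset\cT_H$ is smooth of dimension $n$. Its tangent space is the sum of $T_pH$ and the line $\{\tau_2=\tau_3=\mu\tau_1\}$ in $K$. Both $x_1$ and $x_2$ are local isomorphisms from it to $X$. The germ $\rho=x_2\circ x_1^{-1}$ fixes $H$ pointwise and satisfies $c\circ\rho=\mu c$ by \eqref{eq:three-term}. Lemma~\ref{lem:tangent} applies at every nearby point of the diagonal, so along $H$ the differential of $\rho$ multiplies the direction of $\ell$ by $\mu$.

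We apply Koenigs' linearization argument with parameters. In any coordinates with $H=\{w=0\}$, we have
\[
u\circ\rho=u+O(|w|),\qquad w\circ\rho=\mu w+O(|w|^2).
\]
Choose $\theta$ with $\theta^2<|\mu|<\theta$. Near $p$, we have $|w\circ\rho|\le\theta|w|$. The increments of the sequences $u\circ\rho^k$ and $\mu^{-k}w\circ\rho^k$ are therefore $O(\theta^k|w|)$ and $O((\theta^2/|\mu|)^k|w|^2)$, respectively. On a smaller neighbourhood all iterates are defined, and both sequences converge uniformly. Their limits are coordinates in which $\rho(u,w)=(u,\mu w)$. In these coordinates, $\partial/\partial w$ spans the $\mu$-eigenspace along $H$, which proves (1).
\end{proof}

We call this the \emph{chart of $(H,\ell)$}. We identify $B$ with $H$ and write $\pi(u,w)=u$. Put
\[
\widehat N=\{(u,w)\in B\times\Cb:(u,\mu^kw)\in N\text{ for all large }k\}.
\]
This set is invariant under $w\mapsto\mu^{\pm1}w$, and it agrees with $N$ on $B\times\Db$ by Lemma~\ref{lem:chart}(2).

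For an open set $A\subset B$, let $V(A)$ consist of the holomorphic functions on $A$ which, on every relatively compact open subset of $A$, are uniform limits of holomorphic functions with graph in $\widehat N$. Let $V_u$ be the set of germs at $u$ of such functions. By the implicit function theorem, the limit germs at $(u,w)\in B\times\Db$ transverse to the fibre of $\pi$ are exactly the graphs of the $\varphi\in V_u$ with $\varphi(u)=w$.

\begin{lem}\label{lem:vector-space}
If $B$ is sufficiently small, then every $V(A)$ is a real vector space. Hence so is every $V_u$.
\end{lem}

\begin{proof}
Put $u_i=u(x_i)$ and $w_i=w(x_i)$ on $\cT_H$, and let $\{i,j,k\}=\{1,2,3\}$. By Lemma~\ref{lem:tangent}, the functions $(u_i,w_j,w_k)$ are local coordinates on $\cT_H$. We shrink $B$ so that they are valid near the whole diagonal. The diagonal is $\{w_j=w_k=0\}$, and along it $u_j=u_k=u_i$ and $\sum_a m_a\,dw_a=0$. Therefore
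\begin{equation}\label{eq:almost-linear}
m_iw_i=-m_jw_j-m_kw_k+O(|w_j|^2+|w_k|^2).
\end{equation}

Let $\varphi_j,\varphi_k$ be holomorphic on an open set $A''\subset B$, with graphs in $\widehat N$, and let $A'\Subset A''$. Substitute $w_j=\varepsilon s_j$ and $w_k=\varepsilon s_k$, and consider the equations
\[
s_j=\varphi_j(u_j),\qquad s_k=\varphi_k(u_k).
\]
At $\varepsilon=0$, they have the solution $(\varphi_j(u_i),\varphi_k(u_i))$, and their Jacobian in $(s_j,s_k)$ is the identity. For small $\varepsilon$ they thus have a nearby solution, holomorphic in $u_i\in A'$. Along this solution, \eqref{eq:almost-linear} gives
\[
\frac{w_i}{\varepsilon}\longrightarrow-\frac{m_j\varphi_j+m_k\varphi_k}{m_i}
\qquad(\varepsilon\to0)
\]
uniformly on $A'$. When $\varepsilon$ is a high power of $\mu$, the points $x_j$ and $x_k$ are neutral, so $x_i$ is neutral by \eqref{eq:three-term}. The graph of $w_i/\varepsilon$ then lies in $\widehat N$.

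Passing to limits, we find that $V(A)$ is stable under the operations
\[
(\varphi,\psi)\longmapsto-\frac{\varphi+\psi}{n-1},
\qquad
(\varphi,\psi)\longmapsto-\varphi-(n-1)\psi.
\]
It contains $0$ because $H$ is neutral. The second operation therefore gives multiplication by $-1$ and by $-(n-1)$, and the first then gives addition. Moreover, $V(A)$ is stable under multiplication by $\mu$ and under locally uniform limits. It is thus a closed $\Zb[1/n]$-module, and $\Zb[1/n]$ is dense in $\Rb$.
\end{proof}

Flexibility can now be read off from the first jets of $V_u$.

\begin{prop}\label{prop:criterion}
For $u\in B$, the following conditions are equivalent.
\begin{enumerate}[\normalfont(a)]
\item The fibre $\{u\}\times\Db$ meets $U$.
\item Evaluation $V_u\to\Cb$ is surjective, and the differentials at $u$ of the germs in its kernel span $T_u^*H$ over $\Cb$.
\item The fibre $\{u\}\times\Db$ is contained in $U$.
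\end{enumerate}
In particular, a point $z$ of the chart lies in $U$ if and only if $\pi(z)$ does.
\end{prop}

\begin{proof}
Suppose that $(u,w)\in U$. Every nearby point of the fibre lies on a limit germ transverse to the fibre. The image of evaluation is thus a real subspace with non-empty interior, and equals $\Cb$. The graph of $\varphi$ has conormal $dw-d\varphi$. By flexibility, the covectors $d\varphi(u)$ with $\varphi\in V_u$ and $\varphi(u)=w$ are Zariski dense in $T_u^*H$. Their differences span $T_u^*H$ and come from the kernel of evaluation. This proves (b).

Suppose that (b) holds. It then holds for a finite-dimensional real subspace $V'\subset V(A)$, where $A$ is a neighbourhood of $u$. It continues to hold for $V'$ at every nearby point $u'$, since the kernels of a continuous family of surjections vary continuously. Given $w'\in\Db$, choose $\varphi\in V'$ with $\varphi(u')=w'$. The graphs of $\varphi+\psi$, with $\psi\in V'$ and $\psi(u')=0$, are limit germs at $(u',w')$. Their slopes form a translate of a real subspace containing a complex basis of $T_{u'}^*H$. Such a set is Zariski dense, so $(u',w')$ is flexible. This proves (c), which clearly implies (a).
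\end{proof}

\subsection{Propagation of flexibility}\label{subsec:propagation}

Different balanced lines give different retractions onto the same divisor. Comparing them lets us move along that divisor.

Let $\cW\subset\Pb(T^*X)$ be the set of tangent hyperplanes that are transverse to $n$ balanced lines with linearly independent directions. The balanced locus of $\Sigma$ is \'etale over $X$, so $\cW$ is the image of a Zariski open set under an \'etale map. Hence $\cW$ is Zariski open.

\begin{lem}\label{lem:along-divisor}
Let $H$ be a neutral smooth hypersurface germ at a point of $U$, with tangent hyperplane in $\cW$. Then $U$ contains a dense Zariski open subset of the constant cycle divisor $D$ containing $H$.
\end{lem}

\begin{proof}
Let $D^\circ$ be the set of smooth points of $D$ whose tangent hyperplane lies in $\cW$. It is Zariski open in $D$ and contains a dense subset of a small representative of $H$. Thus it is connected and meets $U$. It suffices to show that membership in $U$ is locally constant on $D^\circ$.

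Fix $a\in D^\circ$ and balanced lines $\ell_1,\ldots,\ell_n$ at $a$, transverse to $D$, with independent directions $\xi_1,\ldots,\xi_n$. Let $\pi_j$ be the retraction in the chart of $(D,\ell_j)$. We use the coordinates $(u,w)$ of the first chart, and scale the $\xi_j$ so that $dw(\xi_j)=1$. For $u$ near $a$ and $w$ small, put
\[
\Phi_j(u,w)=\pi_j(u,w)\in D\qquad(2\le j\le n).
\]
Two applications of Proposition~\ref{prop:criterion} show that $\Phi_j(u,w)\in U$ if and only if $u\in U$. Furthermore,
\[
\Phi_j(u,0)=u,\qquad
\frac{\partial\Phi_j}{\partial w}(a,0)=\xi_1-\xi_j.
\]
These $n-1$ vectors form a basis of $T_aD$. The map
\[
(w_2,\ldots,w_n)\longmapsto\Phi_n\bigl(\cdots\Phi_3(\Phi_2(a,w_2),w_3)\cdots,w_n\bigr)
\]
therefore covers a neighbourhood of $a$ in $D$, on which membership in $U$ is constant.
\end{proof}

\begin{prop}\label{prop:global}
If $\cW$ and $U$ are non-empty, then $U=X$.
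\end{prop}

\begin{proof}
The image of $\cW$ in $X$ is a dense Zariski open set, so its intersection $U'$ with $U$ is open and non-empty. A transverse line close to a balanced line at a point of $U'$ meets $U'$ in at least $n+1$ points. Label it so that $z_1,\ldots,z_n\in U'$. By flexibility, choose limit germs at these points that are independent along the line and have tangent hyperplanes in $\cW$.

Approximate these germs as in the proof of Lemma~\ref{lem:transfer}. All the stated conditions are open. We thus obtain a transverse line with $z_i\in U$, together with \emph{neutral} smooth germs $H_i$ at $z_i$ that are independent along it and have tangent hyperplanes in $\cW$. Lemma~\ref{lem:along-divisor} gives dense Zariski open subsets $D_i^\circ\subset U$ of the divisors containing the $H_i$.

Let $G$ be the set of points $x\in X$ lying on a transverse line whose other points can be labelled so that $z_i\in D_i^\circ$ for all $i$. This set is constructible. We claim that it has non-empty interior. The nearby lines meeting all the $H_i$ form an $n$-dimensional manifold, on which $x$ is a local isomorphism to $X$. By \eqref{eq:incidence}, the kernel of $dz_i$ on this manifold is given by $\alpha=-t(z_i)\beta$ and $a_j(\beta)=0$ for $j\ne i$. It has dimension one, so $z_i$ is a submersion onto $H_i$. The conditions $z_i\in D_i^\circ$ therefore hold on a dense open subset of the manifold, which proves the claim. Hence $G$ contains a dense Zariski open subset $G'$ of $X$.

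Let $x\in G'$, and choose a line as in the definition of $G$, with remaining point $y$. For every $x'$ near $x$, the line joining $x'$ to $y$ is transverse and has its other $n$ points in $U$. By Lemma~\ref{lem:transfer}(2), the point $x'$ is flexible if and only if $y$ is. Thus flexibility is locally constant on $G'$. Since $G'$ is connected and meets $U$, we obtain $G'\subset U$.

Finally, let $x\in X$ be arbitrary. By generic smoothness of the projection from $x$, a general line through $x$ is transverse. Its other $n+1$ points lie in $G'$, because $X\smallsetminus G'$ has dimension less than $n$. Lemma~\ref{lem:transfer}(2) shows that $x$ is flexible.
\end{proof}

\subsection{Crossings of constant cycle divisors}\label{subsec:crossing}

It remains to produce one open set of flexible points. We first give a criterion and then verify it at an explicit equation.

Let $H_1,\ldots,H_n$ be smooth hypersurface germs at $p$, with conormal fields $a_1,\ldots,a_n$. Let $\ell_1,\ell_2$ be balanced lines at $p$ transverse to all the $H_i$, with direction fields $\xi_1,\xi_2$. On $Y=H_1\cap H_n$, consider the cross-ratio
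\begin{equation}\label{eq:kappa}
\kappa=\frac{a_n(\xi_2)\,a_1(\xi_1)}{a_n(\xi_1)\,a_1(\xi_2)}.
\end{equation}
It is independent of the scaling of the four fields.

\begin{prop}\label{prop:crossing}
Suppose that the $H_i$ are neutral, that their conormals at $p$ are linearly independent, and that $\kappa$ is non-constant on $Y$. Then $U$ is non-empty.
\end{prop}

\begin{proof}
Work in the chart of $(H_1,\ell_1)$. The germs $H_2,\ldots,H_n$ are the graphs of functions $u_2,\ldots,u_n\in V_p$. These functions are local coordinates on $H_1$ centred at $p$, and $Y=\{u_n=0\}$.

We obtain further elements of $V_p$ from the contraction $\rho$ in the chart of $(H_1,\ell_2)$. The germ $\rho^k(H_n)$ is neutral and contains $Y$. Put $s_k=\mu^{-k}-1$. Along $Y$, its conormal is
\[
a_n\circ d\rho^{-k}=a_n+s_k\frac{a_n(\xi_2)}{a_1(\xi_2)}\,a_1.
\]
This form agrees with $a_n$ on $TH_1$ and takes the value $(1+s_k\kappa)a_n(\xi_1)$ on $\xi_1$. Since $\kappa(p)\ne0$, for large $k$ the germ $\rho^k(H_n)$ is the graph of a function
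\[
\psi_k=u_n\theta_k\in V_p,\qquad\theta_k|_Y=\frac1{1+s_k\kappa},
\]
with $\theta_k$ holomorphic.

Fix two distinct large integers $k,l$, and let $f_1,\ldots,f_{n+1}$ be the functions
\[
u_2,\ldots,u_n,\ \psi_k,\ \psi_l.
\]
They are linearly independent over $\Cb$. Indeed, restriction to $Y$ eliminates $u_2,\ldots,u_{n-1}$ from any relation. Dividing by $u_n$ and restricting again gives a relation among $1$, $(1+s_k\kappa)^{-1}$, and $(1+s_l\kappa)^{-1}$. This relation is trivial because $\kappa$ is non-constant.

Consider the real analytic function
\[
\Delta=\det\Bigl(\overline{f_j},\ f_j,\ \frac{\partial f_j}{\partial u_2},\ \ldots,\ \frac{\partial f_j}{\partial u_n}\Bigr)_{1\le j\le n+1}
=\sum_{j=1}^{n+1}\overline{f_j}\,M_j,
\]
where the cofactors $M_j$ are holomorphic. The last cofactor is
\[
M_{n+1}=\pm\Bigl(\psi_k-\sum_{i=2}^nu_i\frac{\partial\psi_k}{\partial u_i}\Bigr)
=\mp u_n\sum_{i=2}^nu_i\frac{\partial\theta_k}{\partial u_i}.
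\]
It is non-zero because $\theta_k$ is a non-constant power series. If $\Delta$ vanished identically, polarization would give $\sum_j\overline{f_j(u')}M_j(u)=0$ for all $u,u'$ near $p$. Independence of the $f_j$ would then force every $M_j$ to vanish. Hence $\Delta(u)\ne0$ at points $u$ arbitrarily close to $p$.

At such a point, let $V'\subset V_u$ be the real span of the $f_j$. The map $f\mapsto(\overline{f(u)},f(u),df(u))$ extends to a complex linear isomorphism
\[
V'\otimes_{\Rb}\Cb\xrightarrow{\ \sim\ }\Cb\oplus\Cb\oplus T_u^*H_1.
\]
Its first two components are independent, so evaluation $V'\to\Cb$ is surjective. Their common kernel is the complexification of the kernel of evaluation, and it maps onto $T_u^*H_1$. This is condition (b) of Proposition~\ref{prop:criterion}.
\end{proof}

The germs $H_i$ will come from lines of maximal contact. Suppose that $\ell$ is balanced at $p$ and $\ell\cdot X=(n+2)p$, so that $t_0=0$ in \eqref{eq:normal-form}. A nearby point $(\tau,\alpha)$ lies on a nearby line of maximal contact, with direction $(1,\beta)$, when
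\begin{equation}\label{eq:maximal}
F(\tau+t,\alpha+\beta t)\equiv0\pmod{t^{n+2}}.
\end{equation}
The linearization of these $n+2$ equations is
\begin{equation}\label{eq:maximal-linear}
\alpha\cdot g(t)+t\beta\cdot g(t)+(n+2)\tau\,t^{n+1}\equiv0\pmod{t^{n+2}}.
\end{equation}
Since $\ell$ is balanced, this system is invertible in the unknowns $\beta$, $\tau$, and the component $\alpha\cdot g(0)$ of $\alpha$. The contact points therefore form a smooth hypersurface germ $H(\ell)\subset X$ transverse to $\ell$. It is neutral by \eqref{eq:line}.

\begin{prop}\label{prop:general}
A general $X$ has a point $p$ with $n$ balanced lines $\ell_1,\ldots,\ell_n$ of maximal contact such that, for $H_i=H(\ell_i)$:
\begin{enumerate}[\normalfont(1)]
\item the directions of the $\ell_i$ are independent, and so are the conormals of the $H_i$;
\item every $\ell_j$ is transverse to every $H_i$;
\item the function $\kappa$ in \eqref{eq:kappa} has non-zero differential at $p$.
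\end{enumerate}
\end{prop}

\begin{proof}
These are constructible conditions on $(F,p,\ell_1,\ldots,\ell_n)$, since the jets involved are computed by implicit differentiation. By Chevalley's theorem, the equations $F$ admitting such a configuration form a constructible set. This set is also open in the classical topology. Indeed, the germs $H_i$ and the fields $\ell_j$ deform with $F$, and by (1) the deformed germs still meet. It is therefore enough to find one example. The example need only be smooth at $p$, since all the constructions take place near that point.

Take affine coordinates $y_0,y_1,\ldots,y_n$ centred at $p$. With indices $i,j$ ranging over $1,\ldots,n$, and with a parameter $s\in\Cb$, put
\[
F_s=y_0+\sum_{i<j}y_iy_j
+\sum_{i\ne j}y_j\Bigl(\sum_{k=2}^{n-1}j^{k-1}y_i^k+y_i^{n+1}\Bigr)
+\sum_iy_i^{n+2}+s\,y_0y_1y_n^n.
\]
We use $y_1,\ldots,y_n$ as local coordinates on $\{F_s=0\}$. Let $\ell_i$ be the $y_i$-axis, with parameter $t$. Then $F_s|_{\ell_i}=t^{n+2}$, and the normal derivatives along $\ell_i$ are
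\[
g_0=1,\qquad g_j=\sum_{k=1}^{n-1}j^{k-1}t^k+t^{n+1}\qquad(j\ne0,i).
\]
The Vandermonde matrix $(j^{k-1})$ is invertible, so $\ell_i$ is balanced. No $g_j$ has a term in $t^n$. The coefficient of $t^{n+1}$ in \eqref{eq:maximal-linear} therefore gives the conormal of $H_i$ at $p$:
\[
a_i=(n+2)\,dy_i+\sum_{j\ne i}dy_j.
\]
These forms are independent and have no zero coefficient. This proves (1) and (2) for every $s$.

For (3), we determine the dependence on $s$. The monomial $y_0y_1y_n^n$ vanishes to order at least $n+1\ge4$ along $\ell_1$ and $\ell_2$. Hence the first jets at $p$ of the fields $\xi_1,\xi_2$, and the second jet of $H_1$, are independent of $s$.

Along $\ell_n$, this monomial vanishes to order two. Put $\sigma=y_1+\cdots+y_{n-1}$, and solve \eqref{eq:maximal} in terms of $\alpha_j=y_j$ for $1\le j<n$. The coefficients of $1$ and $t$ in \eqref{eq:maximal-linear} give $\alpha_0=0$ and $\beta_0=-\sigma$ to first order. The quadratic contribution of the last term of $F_s$ to \eqref{eq:maximal} is thus
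\[
s(\alpha_0+\beta_0t)(\alpha_1+\beta_1t)t^n\equiv-s\,\sigma y_1\,t^{n+1}\pmod{t^{n+2}}.
\]
By \eqref{eq:maximal-linear}, it is cancelled by adding $s\sigma y_1/(n+2)$ to $\tau$. Therefore $H_n$ has an equation
\[
(n+2)y_n+\sigma+q(y_1,\ldots,y_{n-1})-s\,\sigma y_1+O(|y|^3)=0,
\]
where the quadratic form $q$ is independent of $s$.

Normalize $\xi_j(p)=\partial/\partial y_j$ for $j=1,2$, so that $a_n(\xi_j)=1$ at $p$. To first order, the terms involving $s$ in $a_n(\xi_2)$ and $a_n(\xi_1)$ are $-sy_1$ and $-s(y_1+\sigma)$, respectively. On $T_pY$, we obtain
\[
d\log\kappa=\bigl(d\log\kappa\bigr)\big|_{s=0}+s\,d\sigma.
\]
Since $n\ge3$, the forms $dy_1,dy_n,d\sigma$ are independent. Hence $d\sigma$ is not a combination of $a_1=(n+1)dy_1+dy_n+d\sigma$ and $a_n=(n+2)dy_n+d\sigma$. It is therefore non-zero on $T_pY$, and (3) holds for all but at most one value of $s$.
\end{proof}

\subsection{Density of orbits}\label{subsec:proofs}

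We now combine the crossing criterion with propagation.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be smooth and carry the configuration of Proposition~\ref{prop:general}. Then $T_pH_1\in\cW$, and $U$ is non-empty by Proposition~\ref{prop:crossing}. By Proposition~\ref{prop:global}, every point of $X$ is flexible.

Fix $x\in X$. The line joining $x$ to a general point $y$ is transverse. Lemma~\ref{lem:transfer}(1) therefore shows that
\[
O_x^-=\{y\in X:c(y)=-c(x)\}
\]
is dense. Choose $x'\in O_x^-$. The same argument applies to $x'$, and $O_{x'}^-=O_x$. This proves (1).

Let $\phi$ be a non-constant holomorphic map from a disc to $X$, and choose $\zeta$ with $\phi'(\zeta)\ne0$. By flexibility, some limit germ $\{f=0\}$ at $\phi(\zeta)$ is transverse to $\phi'(\zeta)$. Then $f\circ\phi$ has a simple zero at $\zeta$. By Hurwitz's theorem, $f_k\circ\phi$ has a zero near $\zeta$ for large $k$. The hypersurface $\{f_k=0\}$ is smooth and neutral near the image of this zero, so Lemma~\ref{lem:neutral} gives (2).
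\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arithmetic}]
The group $\operatorname{Aut}(\Cb/\overline{\Qb})$ permutes the countably many constant cycle divisors, so each is defined over $\overline{\Qb}$. Every disc in $C$ meets such a divisor $D$. Either $C\subset D$, or $C\cap D$ consists of algebraic points. In both cases the disc contains an algebraic point of the orbit $N$.
\end{proof}

\subsection{Constant cycle divisors on arbitrary smooth hypersurfaces}\label{subsec:all-smooth}

We finish without any generality assumption. The osculating correspondence expands volume, and we use this to force the preimages of one constant cycle divisor into every open set.

\begin{proof}[Proof of Theorem~\ref{thm:all-smooth}]
Consider the points $p\in X$ lying on a line along which $F$ vanishes to order at least $n+2$ at $p$. The line is allowed to lie in $X$. These points are neutral, because in either case the intersection product of the line with $X$ is $(n+2)[p]$. They form a closed family over the space of equations, whose general fibre has dimension at least $n-1$ by \cite{Bazhov} or Proposition~\ref{prop:general}. By semicontinuity and Lemma~\ref{lem:neutral}, every smooth $X$ contains a constant cycle divisor $D$.

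Contact of order at least $n+1$ at a given point of $X$ imposes $n$ equations on the $\Pb^n$ of lines through that point, so such lines exist at every point. At a general point they are not contained in $X$, since $N\ne X$. Choose an irreducible $n$-dimensional family of them dominating $X$, and take a smooth projective model $S_1$ on which the contact and residual points define morphisms $e_1,r_1\colon S_1\to X$. Put $\lambda=n+1$. By \eqref{eq:line} and (M1), we have $c\circ r_1=-\lambda\,c\circ e_1$ everywhere. By (M2), the map $r_1$ is also generically finite.

Desingularizing a dominant component of the $k$-fold composite gives generically finite morphisms $e_k,r_k\colon S_k\to X$ with
\[
c\circ r_k=(-\lambda)^k\,c\circ e_k,
\qquad
r_k^*\nu=\lambda^{2k}e_k^*\nu,
\]
where $\nu$ is the volume form defined by $\Omega$. Put $\delta_k=\deg e_k$. Integration gives $\deg r_k=\lambda^{2k}\delta_k$.

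The divisor $D$ is ample. By the Poincar\'e--Lelong formula, its current of integration is $\omega+dd^c\eta$, where $\omega$ is a K\"ahler form and $\eta$ is the logarithm of the norm of a defining section. The function $\eta$ is integrable. Let $\chi\ge0$ be a non-zero smooth function supported in a prescribed open set. Then
\begin{equation}\label{eq:FMT}
\int_{r_k^*D}e_k^*(\chi\,\omega^{n-1})
=\int_{S_k}r_k^*\omega\wedge e_k^*(\chi\,\omega^{n-1})
+\int_{S_k}(r_k^*\eta)\,e_k^*(dd^c\chi\wedge\omega^{n-1}).
\end{equation}

Below, the $C_i$ are positive constants independent of $k$. Since $\omega^n$ and $\nu$ are comparable, the product of the eigenvalues of $r_k^*\omega$ with respect to $e_k^*\omega$ is at least $C_1\lambda^{2k}$ wherever $e_k$ is \'etale. By the inequality of arithmetic and geometric means, the first term on the right of \eqref{eq:FMT} is at least $C_2\lambda^{2k/n}\delta_k$. The absolute value of the second is at most
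\[
C_3\int_{S_k}|r_k^*\eta|\,e_k^*\nu
=C_3\lambda^{-2k}\int_{S_k}r_k^*(|\eta|\nu)
=C_3\,\delta_k\int_X|\eta|\,\nu.
\]
Thus \eqref{eq:FMT} is positive for large $k$. Some component of $r_k^*D$ is then mapped by $e_k$ onto a divisor meeting the support of $\chi$. This divisor is neutral because $D$ is neutral and $c\circ r_k=(-\lambda)^k\,c\circ e_k$.
\end{proof}

\end{document}
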